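\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Harmonic measure on Ahlfors regular sets]{Absolute continuity of harmonic measure on Ahlfors regular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subseteq\R^{d+1}$ be an open set with exterior corkscrews and let $E\subseteq\partial\Omega$ lie in an Ahlfors $d$-regular set. We prove that harmonic measure satisfies a weak $A_\infty$ estimate with respect to $\cH^d$ on all of $E$. Nothing is assumed about the interior of $\Omega$ or the rectifiability of the regular set. The estimate also holds if $\Omega^c$ is uniformly of dimension $s>d$, a sharp range, or if $\Omega^c$ separates space locally, as it does for simply connected planar domains. We also give a necessary and sufficient condition for the estimate in its form for unions of balls, a characterization of rectifiable absolute continuity by densities, and a Hayman--Wu theorem in all dimensions.
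\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Suppose a piece $E$ of the boundary of $\Omega\subseteq\R^{d+1}$ lies in a set of controlled $d$-dimensional size. Must harmonic measure $\omega$ be absolutely continuous with respect to $\cH^d$ on $E$? For simply connected planar domains this is so when $E$ lies in a line ({\O}ksendal \cite{Ok}), in a bi-Lipschitz curve (Kaufman and Wu \cite{KW}), or in any rectifiable curve (Bishop and Jones \cite{BJ}). Some hypothesis on $\Omega$ is needed. There is a planar domain with Ahlfors regular boundary whose harmonic measure charges a set of length zero \cite[Lemma 8.1]{BJ}, and a topological ball in $\R^3$ whose harmonic measure charges a one-dimensional subset of a plane \cite{Wu}.

\begin{definition}
A closed set $Z$ is \emph{Ahlfors regular} if $\cH^d(Z\cap B(z,r))\sim r^d$ for $z\in Z$ and $0<r<\diam Z$. An open set $\Omega$ has \emph{exterior corkscrews} if each ball centered on $\partial\Omega$, of radius less than $\diam\partial\Omega$, contains a ball of comparable radius disjoint from $\Omega$. An \emph{NTA domain} \cite{JK} is a domain with exterior corkscrews that is also uniform, a quantitative form of connectedness.
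\end{definition}

Wu \cite{Wu} proved absolute continuity on $\Gamma\cap\partial\Omega$ when $\Omega$ has exterior corkscrews and $\Gamma$ is a topological sphere bounding two NTA domains whose own harmonic measures are absolutely continuous. Her theorem has been extended in two directions. Azzam replaced $\Gamma$ by an arbitrary regular set, at the price of a stronger hypothesis on $\Omega$.

\begin{theorem}[{\cite{Azz}}]\label{t:azzam}
Let $\Omega$ be an NTA domain. Suppose a bounded Borel set $E\subseteq\partial\Omega$ has a bi-Lipschitz embedding into a metric space in which balls of radius $r<r_0$ centered on the image have $\cH^d$-measure comparable to $r^d$. Then $\omega|_E\ll\cH^d$. Moreover, after removing from $E$ an arbitrarily small fraction of its harmonic measure, one is left with a set $E'$ on which $\omega$ and $\cH^d$ are $A_\infty$-equivalent.
\end{theorem}

He also asked how far the NTA hypothesis can be relaxed. Akman, Azzam and Mourgoglou kept the surface and weakened the hypothesis on $\Omega$.

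\begin{theorem}[{\cite[Corollary I]{AAM}}]\label{t:aam}
Let $\Omega$ be a Wiener regular domain with $\cH^d_\infty(B(\xi,r)\setminus\Omega)\gtrsim r^d$ for $\xi\in\partial\Omega$ and small $r$. If $\Gamma$ is Ahlfors regular and splits $\R^{d+1}$ into two NTA domains, then $\omega\ll\cH^d$ on $\Gamma\cap\partial\Omega$.
\end{theorem}

Both theorems need quantitative connectedness, either of $\Omega$ or of the two sides of $\Gamma$. More is known when the whole boundary is Ahlfors regular. Corkscrews on both sides then give a weak $A_\infty$ estimate, by David and Jerison \cite{DJ} and Bennewitz and Lewis \cite{BL}. That estimate is characterized geometrically in \cite{AHMMT}, and the characterization was recently refined in \cite{Cap}. On the other hand, an NTA domain with $\cH^d(\partial\Omega)<\infty$ can have $\omega\not\ll\cH^d$ \cite{AMT}.

\subsection{Main results}
We show that connectedness can be dropped from Theorem \ref{t:azzam}. Our hypothesis on $E$ is the following.

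\begin{definition}
A set $E\subseteq\R^{d+1}$ is \emph{$(A,r_0)$-subregular} if some Radon measure $\sigma$ satisfies
\begin{equation}\label{e:sub}
r^d\le\sigma(B(\xi,r))\le Ar^d\qquad\text{for all }\xi\in E,\ 0<r\le r_0.
\end{equation}
\end{definition}

Subsets of Ahlfors regular sets are subregular, and so are the sets in Theorem \ref{t:azzam} (see the appendix). Our hypothesis on $\Omega$ involves only its complement.

\begin{definition}
Let $0<c<1$ and $d<s\le d+1$. A ball $B$ of radius $r$ is \emph{$(c,s)$-obstructed} for $\Omega$ if at least one of the following holds.
\begin{enumerate}[(O1)]
\item $\cH^s_\infty(B\setminus\Omega)\ge cr^s$.
\item $B$ contains two open balls of radius $cr$ such that, if $V$ is the convex hull of their union, no component of $\Omega\cap V$ meets both.
\end{enumerate}
\end{definition}

Exterior corkscrews give (O1) with $s=d+1$. For a simply connected planar domain, every ball centered on the boundary satisfies (O2), by Lemma \ref{l:obs}.

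\begin{theorem}\label{t:main}
Let $d\ge1$, let $\Omega\subseteq\R^{d+1}$ be open, and let $E\subseteq\partial\Omega$ be $(A,r_0)$-subregular. Suppose every ball centered on $E$ of radius at most $r_0$ is $(c,s)$-obstructed. There are $C,\alpha>0$, depending only on $A,c,d,s$, such that
\begin{equation}\label{e:main}
\omega^x(F)\le C\left(\frac{\cH^d_\infty(F)}{r^d}\right)^{\alpha}\omega^x(4B)
\end{equation}
for every ball $B$ centered on $E$ of radius $r\le r_0/12$, every Borel set $F\subseteq E\cap B$, and every $x\in\Omega\setminus2B$. In particular, harmonic measure vanishes on all $\cH^d$-null Borel subsets of $E$.
\end{theorem}

Compared with Theorem \ref{t:azzam}, there is no assumption on the interior of $\Omega$, no part of $E$ is discarded, and the bound is a power. The set $E'$ is recovered in Remark \ref{r:E'}. In the plane, Theorem \ref{t:main} extends the Bishop--Jones theorem from Ahlfors regular curves to Ahlfors regular sets, which need not lie in any rectifiable curve.

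The range $s>d$ is sharp for every $d$. Indeed, the product of the Bishop--Jones example with $\R^{d-1}$ satisfies (O1) with $s=d$, and absolute continuity fails on its Ahlfors regular boundary. So the hypothesis on $\Omega$ in Theorem \ref{t:aam} does not suffice for general regular sets. By \cite{AMT}, the upper bound in \eqref{e:sub} cannot be replaced by finiteness of $\sigma$.

When $s=d$ we can still decide when the estimate holds, in its form for unions of balls. A \emph{ball set} is a finite, possibly empty, union $K=\bigcup_i\ol B(x_i,r_i)$, and we put $m(K)=\sum r_i^d$. For Brownian motion, let $\tau_U$ be the exit time from $U$, let $T_K$ be the entrance time to $K$, and put $h_K(x)=\bP^x(T_K<\tau_\Omega)$.

\begin{definition}
A ball $B$ of radius $r$ is \emph{$c$-leaky} (relative to $E$) if every ball set $K$ with centers in $E$ and $m(K)\le cr^d$ satisfies
\[
\frac1{|B|}\int_B\bP^x\big(\tau_\Omega\le T_K\wedge\tau_{2B}\big)\,dx\ge c .
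\]
\end{definition}

\begin{theorem}\label{t:iff}
Let $E\subseteq\partial\Omega$ be $(A,r_0)$-subregular, and suppose $\cH^d_\infty(B(\xi,r)\setminus\Omega)\gtrsim r^d$ for $\xi\in E$ and $r\le r_0$. The following are equivalent, and they imply \eqref{e:main} for small $r$.
\begin{enumerate}[(a)]
\item For some $c>0$, all balls centered on $E$ of radius at most $cr_0$ are $c$-leaky.
\item For some $C,\alpha>0$ we have $h_K(x)\le C(m(K)/r^d)^\alpha\omega^x(4B)$ whenever $B$ is centered on $E$ and has radius $r\le r_0/C$, $K$ is a ball set with centers in $E\cap B$ and $m(K)\le r^d$, and $x\in\Omega\setminus 2B$.
\end{enumerate}
\end{theorem}

Thus it is enough to test an average pole in each ball, whereas the criterion of \cite{BL} tests every pole. A geometric analogue for uniformly rectifiable boundaries is the main result of \cite{Cap}.

In the qualitative problem, the hypothesis on $E$ turns out to be necessary as well as sufficient. Let $\Theta_*(\sigma,\xi)$ and $\Theta^*(\sigma,\xi)$ be the lower and upper limits of $\sigma(B(\xi,r))/r^d$ as $r\to0$.

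\begin{theorem}\label{t:dens}
Let $\Omega$ be a domain, $\omega=\omega^{x_0}$, and $E\subseteq\partial\Omega$ Borel. Suppose that for each $\xi\in E$ there are $c,s$ such that all small balls centered at $\xi$ are $(c,s)$-obstructed. The following are equivalent.
\begin{enumerate}[(a)]
\item Some Radon measure $\sigma$ has $0<\Theta_*(\sigma,\xi)\le\Theta^*(\sigma,\xi)<\infty$ for $\omega$-a.e.\ $\xi\in E$.
\item $0<\Theta_*(\omega,\xi)<\infty$ for $\omega$-a.e.\ $\xi\in E$.
\item $\omega|_E\ll\cH^d$, and $\omega|_E$ is carried by countably many Lipschitz graphs.
\end{enumerate}
\end{theorem}

So, off its rectifiable absolutely continuous part, $\omega$ has lower density $0$ or $\infty$ almost everywhere. For simply connected planar domains Choi \cite{Choi} proved that the value is $0$. For the behavior of $\omega$ at points of zero lower density in arbitrary domains, see \cite{LT}.

Our last result concerns the Green function $G$. We write $\delta_\Omega(y)=\dist(y,\partial\Omega)$.

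\begin{theorem}\label{t:hw}
Suppose all balls centered on $\partial\Omega$ of radius at most $r_0$ are $(c,s)$-obstructed. Let $Z$ be a closed set with $t^d/A\le\cH^d(Z\cap B(z,t))\le At^d$ for $z\in Z$ and $t\le r_0$. There are $p>1$ and $C$, depending only on $A,c,d,s$, such that
\[
\frac1{r^d}\int_{Z\cap B\cap\Omega}\left(\frac{G(x,y)}{\delta_\Omega(y)}\right)^pd\cH^d(y)\le C\left(\frac{\omega^x(40B)}{r^d}\right)^p
\]
for all balls $B$ centered on $\partial\Omega$ of radius $r\le r_0/200$ and all $x\in\Omega\setminus40B$.
\end{theorem}

In a simply connected planar domain, $G/\delta_\Omega$ is comparable, away from the pole, to the modulus of the derivative of the Riemann map to the disk. So this is a local $L^p$ form of the Hayman--Wu theorem \cite{HW}, which Bishop and Jones \cite{BJ} proved for Ahlfors regular curves.

We mention three limitations. Our constants come from compactness and are not explicit. We do not construct the NTA domains with regular boundaries through $E'$ that \cite{Azz} also provides. Finally, we do not know whether $\Theta^*$ can be replaced by $\Theta_*$ in Theorem \ref{t:dens}(a) for arbitrary $\sigma$; Lemma \ref{l:point} allows this when $\omega$ is doubling.

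\subsection{Outline}
As in \cite{Wu,AAM,BL}, the main task is to show that a set of small measure cannot have harmonic measure close to $1$. In Section \ref{s:limits} we study limits of hypothetical counterexamples. Blowing up produces a limit in which $\sigma$ is a multiple of surface measure on a hyperplane, and we choose one for which this multiple is as small as possible. In Section \ref{s:flat} we show that minimality forces flatness to persist at all smaller scales, above a set of definite measure. This contradicts the smallness of the original set. Here we use a Lipschitz subdomain and Dahlberg's theorem, as David and Jerison \cite{DJ} do.

In Section \ref{s:main} we pass to a power bound by iterating over level sets of a maximal function, an idea from \cite{BL}, and prove Theorem \ref{t:main}. Section \ref{s:rest} contains the remaining proofs.

\section{Notation, preliminaries, and Brownian motion}

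Throughout, $n=d+1\ge2$. Balls are open unless marked closed, and $\lambda B$ is the concentric dilate of $B$. We write $|W|$ for Lebesgue measure in $\R^d$ or $\R^n$, and $\av vW$ for the mean of $v$ over $W$. The content $\cH^t_\infty(S)$ is the infimum of $\sum r_i^t$ over covers of $S$ by balls of radii $r_i$. We normalize $\cH^d$ to agree with Lebesgue measure on $\R^d$. Implicit constants may depend on $A,c,d,s$.

For Brownian motion $X_t$ we set $\tau_U=\inf\{t\ge0:X_t\notin U\}$ and $T_K=\inf\{t\ge0:X_t\in K\}$. Harmonic measure $\omega^x$ is the law of $X_{\tau_\Omega}$ on $\{\tau_\Omega<\infty\}$. If $F$ lies in the interior of $K$, then $\omega^x(F)\le h_K(x)$.

We use three standard facts.
\begin{enumerate}[(S1)]
\item Let $W$ be a compact set of positive measure in a connected open set $U$. If $v\ge0$ is superharmonic in $U$, then $\av vW\le C(W,U)\inf_Wv$. This follows by chaining the mean value inequality. In particular $v>0$ or $v\equiv0$.
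\item A bounded sequence of superharmonic functions has a subsequence converging in $L^1_{loc}$ to a superharmonic function \cite[Theorem 3.2.12]{Hor}.
\item If $U\subseteq O$ are open and $\partial U$ has locally finite $\cH^d$-measure in $O$, then $\one_U\in BV_{loc}(O)$. At $|D\one_U|$-a.e.\ point, the blow-ups of $U$ converge in $L^1_{loc}$ to a half-space, and those of $|D\one_U|$ converge weakly to $\cH^d$ on its boundary \cite[Proposition 3.62, Theorem 3.59]{AFP}.
\end{enumerate}

We need the following special case of the $A_\infty$ property in Lipschitz domains.

\begin{theorem}[{\cite{Dah}}]\label{t:dahl}
Let $\psi:\R^d\to[-2,5]$ be $20$-Lipschitz for the norm $|\cdot|_\infty$, and let $D=\{(z,t):|z|_\infty<4,\ \psi(z)<t<8\}$. There is $q=q(d)$ such that
\[
\omega_D^x\big(\{(z,\psi(z)):z\in S\}\big)\gtrsim|S|^q
\]
for all closed $S\subseteq[-\frac12,\frac12]^d$ and $x\in[-\frac12,\frac12]^d\times[6,7]$.
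\end{theorem}

The next lemma is a version of Bourgain's estimate \cite{Bou}.

\begin{lemma}\label{l:bour}
Let $t>d-1$, let $B$ be a ball of radius $r$, and let $S\subseteq\ol B$ be compact. Then $\bP^x(T_S<\tau_{2B})\gtrsim_t r^{-t}\cH^t_\infty(S)$ for all $x\in\ol B$.
\end{lemma}

\begin{proof}
Take $r=1$. Frostman's lemma gives a measure $\mu$ on $S$ with $\mu(S)\gtrsim\cH^t_\infty(S)$ and $\mu(B(y,\rho))\le\rho^t$. Its Green potential in $2B$ is continuous, harmonic off $S$, and zero on $\partial(2B)$. It is $\lesssim_t1$ everywhere and $\gtrsim\mu(S)$ on $\ol B$. Now apply optional stopping.
\end{proof}

\begin{lemma}\label{l:obs}
Let $B$ be a ball of radius $r$.
\begin{enumerate}[(i)]
\item If $B$ contains a $(c,s)$-obstructed ball of radius $r/2$, then $B$ is $(2^{-n}c,s)$-obstructed.
\item If $B$ is $(c,s)$-obstructed, then $\cH^d_\infty(B\setminus\Omega)\gtrsim r^d$.
\item If $\Omega\subsetneq\R^2$ is simply connected and $B$ is centered on $\partial\Omega$, then (O2) holds with $c=1/8$.
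\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate. Under (O1), part (ii) follows from $\cH^s_\infty\le r^{s-d}\cH^d_\infty$ on subsets of $B$. Under (O2), the segment from any point of the first ball to the corresponding point of the second meets $\Omega^c$. So some orthogonal projection of $B\setminus\Omega$ contains a $d$-ball of radius $cr$.

For (iii), choose coordinates so that $B=B(0,r)$ and a continuum in $\ol B(0,r/4)\setminus\Omega$ joins $0$ to $(r/4,0)$. Take the disks of radius $r/8$ centered at $(r/8,\pm r/2)$. A path joining them in their convex hull, prolonged by vertical rays, separates $0$ from $(r/4,0)$. The rays miss the continuum, so the path meets it.
\end{proof}

\begin{lemma}\label{l:kill}
If $B$ is $(c,s)$-obstructed or $c$-leaky, then $\bP^y(\tau_\Omega<\tau_{4B})\gtrsim1$ for $y\in\ol{2B}$. Consequently $h_{\ol{2B}}(x)\lesssim\omega^x(4B)$ for all $x\in\Omega$.
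\end{lemma}

\begin{proof}
In the obstructed case, use Lemma \ref{l:obs}(ii) and apply Lemma \ref{l:bour} to $2B$. In the leaky case, the function $y\mapsto\bP^y(\tau_\Omega<\tau_{4B})$ has mean at least $c$ on $B$ (take $K=\emptyset$). It satisfies the mean value inequality of a superharmonic function in $4B$, so the argument for (S1) applies. The last claim follows from the strong Markov property.
\end{proof}

\section{Configurations and their limits}\label{s:limits}

Fix $c$ and $s$. In the following definition, $v(x)$ plays the role of the probability of leaving $\Omega$ before hitting $F$, and $\nu$ records the size of $F$.

\begin{definition}\label{d:config}
A \emph{configuration} on an open set $O\subseteq\R^n$ consists of a closed set $F$, an open set $\Omega$, Radon measures $\sigma$ and $\nu\ge\cH^d|_F$ on $O$, and a continuous superharmonic function $v:O\setminus F\to[0,1]$ that equals $1$ outside $\Omega$. We require that every ball $B=B(x,r)$ with $x\in F$ and $\ol{4B}\subseteq O$ has $\sigma(B)\ge r^d$, and that
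\begin{equation}\label{e:alt}
B\text{ is $(c,s)$-obstructed for $\Omega$}\qquad\text{or}\qquad r^{-d}\nu(4B)+\av vB\ge c .
\end{equation}
\end{definition}

Configurations can be restricted to smaller open sets. They can also be moved by similarities, if the measures are rescaled like $\cH^d$. The goal of this section and the next is the following.

\begin{proposition}\label{p:key}
For every $M$ there is $\ve=\ve(M,c,d,s)>0$ such that any configuration on $O=B(0,10)$ with $\dist(0,F)=1$, $\sigma(O)\le M$ and $\nu(O)\le\ve$ has $v(0)\ge\ve$.
\end{proposition}

A sequence of configurations on $O$ \emph{converges to} $(F,\sigma,v)$ if $\nu_j\to0$ and $\sigma_j\to\sigma$ weakly in $O$, $\dist(\cdot,F_j)\to\dist(\cdot,F)$ pointwise, and $v_j\to v$ in $L^1_{loc}(O)$.

If $\nu_j\to0$ weakly and the $\sigma_j$ are locally bounded, then a subsequence converges. Indeed, we can arrange convergence of $\sigma_j$ and $F_j$. The bound $\sigma(B(x,r))\ge r^d$ passes to the limit for $x\in F\cap O$ and small $r$. Hence
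\begin{equation}\label{e:F}
F\cap O\subseteq\supp\sigma,\quad\text{and $F$ has locally finite $\cH^d$-measure in $O$.}
\end{equation}
In particular $|F\cap O|=0$, and (S2) gives a limit $v$ that is superharmonic in $O\setminus F$. By (S1), $\{v=0\}$ is a union of components of $O\setminus F$. The same remarks apply to any other sequence of superharmonic functions $O\setminus F_j\to[0,1]$.

The next lemma is the only place where \eqref{e:alt} is used.

\begin{lemma}\label{l:split}
Suppose a sequence converges on $O$ to $(F,\sigma,v)$, where $F\cap O\ne\emptyset$ and $v=0$ a.e. After passing to a subsequence, there are a convex open set $V\subseteq O$, a union $U$ of components of $V\setminus F$ with $0<|U|<|V|$, and continuous superharmonic functions $f_j,g_j:V\setminus F_j\to[0,1]$ such that
\[
f_j,g_j\ge v_j,\qquad f_j+g_j\ge1,\qquad f_j\to\one_{V\setminus U}\ \text{ and }\ g_j\to\one_U\ \text{ in }L^1(V).
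\]
\end{lemma}

\begin{proof}
Choose $x\in F$ and $r$ with $\ol B(x,5r)\subseteq O$, and choose $x_j\in F_j$ tending to $x$. For large $j$ the second alternative in \eqref{e:alt} fails for $B_j=B(x_j,r)$, so $B_j$ is obstructed.

We claim that $\cH^s_\infty(B_j\setminus\Omega_j)\to0$. By \eqref{e:F} and $s>d$, the set $F\cap\ol B(x,2r)$ lies in an open set $N$ of arbitrarily small $\cH^s_\infty$-content. Cover $\ol B(x,2r)\setminus N$ by finitely many balls $B'$ with $\ol{3B'}\subseteq O\setminus F$. For large $j$, $v_j$ is superharmonic in $3B'$ and equals $1$ outside $\Omega_j$. So Lemma \ref{l:bour} gives $\cH^s_\infty(\ol{B'}\setminus\Omega_j)\lesssim r^s\inf_{B'}v_j\to0$. This proves the claim.

Thus $B_j$ satisfies (O2). Passing to a subsequence and halving the radii, we get two fixed balls $B^1,B^2$, with convex hull $V\subseteq O$, such that no component of $\Omega_j\cap V$ meets both. Let $\Omega_j'$ be the union of the components that meet $B^1$. Put
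\[
(f_j,g_j)=(v_j,1)\ \text{ on }\Omega_j'\setminus F_j,\qquad (f_j,g_j)=(1,v_j)\ \text{ elsewhere in }V\setminus F_j.
\]
Near a point of $\Omega_j$, each of these functions is $v_j$ or $1$. Each lies between $v_j$ and $1$, and $v_j=1$ outside $\Omega_j$. So both are continuous and superharmonic. Also $f_j=v_j$ on $B^1$ and $g_j=v_j$ on $B^2$.

Let $f,g$ be subsequential limits. Then $\min(f,g)=0$ and $\max(f,g)=1$ a.e., while $f=0$ a.e.\ on $B^1$ and $g=0$ a.e.\ on $B^2$. Take $U=\{f=0\}$.
\end{proof}

Write points as $(z,t)\in\R^d\times\R$, and let $\pi(z,t)=z$ and $\Pi=\R^d\times\{0\}$. For a half-open cube $I\subseteq\R^d$ with center $z_I$ and side $\ell=\ell(I)$, and for $t\in\R$, set
\begin{gather*}
R(I,t)=(9I)^\circ\times(t-9\ell,t+9\ell),\\
W^+(I,t)=\ol I\times[t+4\ell,t+5\ell],\qquad W^-(I,t)=\ol I\times[t-5\ell,t-4\ell].
\end{gather*}
Let $I_0=[-\frac12,\frac12)^d$, $R=R(I_0,0)$, $W^\pm=W^\pm(I_0,0)$ and $R^\pm=R\cap\{\pm x_n>0\}$. Dyadic cubes are taken from the lattice generated by $I_0$.

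\begin{definition}
For $0\le\theta<\infty$, a sequence of configurations on $R$ is \emph{$\theta$-flat} if
\begin{enumerate}[(F1)]
\item $\sigma_j\to\theta\cH^d|_\Pi$ and $\nu_j\to0$ weakly in $R$,
\item $\dist(p,F_j)\to0$ for every $p\in\Pi\cap R$,
\item $\int_{R^+}v_j\to0$.
\end{enumerate}
Let $\theta_*$ be the infimum of those $\theta$ for which a $\theta$-flat sequence exists, with $\inf\emptyset=\infty$.
\end{definition}

These conditions amount to the convergence of countably many numerical sequences. By a diagonal argument, the infimum is attained if it is finite. By (F2) and the lower bound on $\sigma_j$, we have $\theta_*>0$.

\begin{lemma}\label{l:density}
Suppose a sequence converges on $O$ to $(F,\sigma,v)$. Let $U$ be a union of components of $O\setminus F$ on which $v=0$. Then $\one_U\in BV_{loc}(O)$ and $\sigma\ge\theta_*|D\one_U|$ in $O$. If $\theta_*=\infty$, this means $D\one_U=0$.
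\end{lemma}

\begin{proof}
Since $\partial U\cap O\subseteq F$, (S3) applies. Write $\mu=|D\one_U|$ and $\sigma=\theta(\cdot)\mu+\sigma^{\perp}$, with $\sigma^\perp$ singular to $\mu$. At $\mu$-a.e.\ $x$, the conclusion of (S3) holds, $\theta(x)<\infty$, and
\[
|\sigma-\theta(x)\mu|(B(x,r))=o(\mu(B(x,r))).
\]
Fix such an $x$. Let $U_r,F_r,\sigma_r,v_r$ be the blow-ups at $x$ at scale $r$, rotated so that $U_r$ tends to the upper half-space.

As $r\to0$, we have $\sigma_r\to\theta(x)\cH^d|_\Pi$ and $\int_{R^+}v_r\le|R^+\setminus U_r|\to0$. Any given ball centered on $\Pi$ meets both $U_r$ and its complement for small $r$, so it meets $F_r$. For each small $r$, the rescaled configurations converge on $R$ to $(F_r,\sigma_r,v_r)$. A diagonal sequence is therefore $\theta(x)$-flat, and so $\theta(x)\ge\theta_*$.
\end{proof}

\section{There are no flat sequences}\label{s:flat}

\begin{proposition}\label{p:flat}
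$\theta_*=\infty$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{p:key} from Proposition \ref{p:flat}]
If Proposition \ref{p:key} fails, we obtain a sequence on $O=B(0,10)$ with $\dist(0,F_j)=1$ and $v_j(0)\to0$, converging to some $(F,\sigma,v)$. Since $\av{v_j}{B(0,1)}\le v_j(0)$, the set $\{v=0\}$ contains $B(0,1)$. By Lemma \ref{l:density} its indicator function is a.e.\ constant, so $v=0$ a.e.\ in $O$. Lemma \ref{l:split} now gives a set $U$ whose indicator function is not a.e.\ constant in $V$. This contradicts Lemma \ref{l:density} applied on $V$.
\end{proof}

For the rest of this section we assume $\theta_*<\infty$ and derive a contradiction.

\subsection{The two cases}
Let $2c_*$ be the infimum of $\liminf_j\av{v_j}{W^-}$ over all $\theta_*$-flat sequences. The meaning of a \emph{pair} $(f,g)$ for a configuration, and the value of a constant $c_0$, depend on $c_*$.
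\begin{itemize}
\item If $c_*>0$, the only pair is $(f,g)=(v,0)$, and $c_0=c_*$.
\item If $c_*=0$, a pair is any two continuous superharmonic functions $f,g:O\setminus F\to[0,1]$ with $f\ge v$ and $f+g\ge1$, and $c_0=1/2$.
\end{itemize}
In either case, for a $\theta_*$-flat sequence equipped with pairs,
\begin{equation}\label{e:bottom}
\av{g_j}{W^-}\to0\quad\Longrightarrow\quad\liminf_j\av{f_j}{W^-}\ge2c_0 .
\end{equation}

\begin{lemma}\label{l:start}
There is a sequence of configurations on $2R$, with pairs, that satisfies (F1) and (F2) on $2R$ with $\theta=\theta_*$, and for which $\int_{R^+}f_j+\int_{R^-}g_j\to0$.
\end{lemma}

\begin{proof}
If $c_*>0$, dilate any $\theta_*$-flat sequence by $2$. If $c_*=0$, a diagonal argument gives a $\theta_*$-flat sequence with $\av{v_j}{W^-}\to0$. Pass to a limit. By \eqref{e:F} and (F2) we have $F\cap R=\Pi\cap R$, so $v=0$ a.e.\ in $R$. Apply Lemma \ref{l:split}. The set $U$ must be one of the two halves into which $\Pi$ cuts $V$. After interchanging $f_j$ and $g_j$ if necessary, it is the upper half. Restrict to a small copy of $2R$ in $V$ centered on $\Pi$, and rescale.
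\end{proof}

\subsection{Flatness passes to the next scale}
Consider a configuration with a pair on an open set containing $R(I,t)$, and put $\ell=\ell(I)$. We call $(I,t)$ \emph{clean} if
\begin{enumerate}[(C1)]
\item $F\cap R(I,t)\subseteq\{|x_n-t|\le\ell\}$, and $F$ meets $I\times[t-\ell,t+\ell]$,
\item $\av f{W^-(I,t)}\ge c_0$.
\end{enumerate}
We call $(I,t)$ \emph{$\eta$-light} if
\[
\nu(R(I,t))\le\eta\ell^d,\qquad\av f{W^+(I,t)}\le\eta,\qquad\av g{W^-(I,t)}\le\eta .
\]

\begin{lemma}\label{l:step}
There is $\eta_0\in(0,1]$ such that for every $\gamma>0$ there is $\eta\in(0,\eta_0]$ with the following property. Suppose $I$ is dyadic, $(I,t)$ is clean and $\eta$-light, and $\sigma(R(I,t))\le(\theta_*+\eta_0)|9I|$. Then
\begin{enumerate}[(i)]
\item there is $t'$ with $|t'-t|\le\ell(I)$ such that $(I',t')$ is clean for each child $I'$ of $I$,
\item $\sigma(R(I,t)\cap\pi^{-1}(J))\ge(\theta_*-\gamma)|J|$ for each dyadic $J\subseteq9I$ of side $\ell(I)/2$.
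\end{enumerate}
\end{lemma}

It will be important that $\eta_0$ does not depend on $\gamma$.

\begin{proof}
Normalize so that $(I,t)=(I_0,0)$. Take any sequence of configurations on $R$, with pairs, for which $(I_0,0)$ is clean and $\eta_j$-light, where $\eta_j\to0$, and $\sigma_j(R)\le(\theta_*+1)9^d$. Pass to limits $(F,\sigma,v)$, $f$ and $g$, and let $U=\{f=0\}$.

Since $F\cap R\subseteq\{|x_n|\le1\}$, the set $U$ contains $R\cap\{x_n>1\}$ by lightness and misses $R\cap\{x_n<-1\}$ by (C2). As $v\le f$, Lemma \ref{l:density} gives $\sigma\ge\theta_*|D\one_U|$ in $R$. Testing against functions of $z$ alone, cut off where $|x_n|>2$, shows that the image of $D_n\one_U$ under $\pi$ is Lebesgue measure on $(9I_0)^\circ$. So for each cube $J\subseteq9I_0$,
\[
\liminf_j\sigma_j(R\cap\pi^{-1}(J))\ge\sigma(R\cap\pi^{-1}(J^\circ))\ge\theta_*|J| .
\]
Arguing by contradiction, we see that (ii) holds for small enough $\eta$, whatever the value of $\eta_0\le1$.

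Now suppose in addition that $\sigma_j(R)\le(\theta_*+\eta_j)9^d$. Then
\[
\theta_*9^d\ge\sigma(R)\ge\theta_*|D\one_U|(R)\ge\theta_*D_n\one_U(R)=\theta_*9^d .
\]
Equality forces $|D\one_U|=D_n\one_U$ and $\sigma=\theta_*|D\one_U|$. Hence $\one_U$ is a.e.\ a nondecreasing function of $x_n$. So $U=R\cap\{x_n>t'\}$ up to a null set, for some $|t'|\le1$, and $\sigma$ is $\theta_*\cH^d$ on the plane $\{x_n=t'\}$. Since $\partial U\cap R\subseteq F\cap R\subseteq\supp\sigma$, the set $F$ coincides with this plane in $R$. Below the plane $g=0$, because $\av g{W^-}=0$.

For each child $I'$, the closure of $R(I',t')$ lies in $R$. So $(I',t')$ satisfies (C1) for large $j$. The restrictions to $R(I',t')$ form, after rescaling, a $\theta_*$-flat sequence. By \eqref{e:bottom}, $(I',t')$ also satisfies (C2) for large $j$. Arguing by contradiction again, we obtain $\eta_0$ for which (i) holds with $\eta=\eta_0$, and hence with every smaller $\eta$.
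\end{proof}

\subsection{The stopping time}
Fix $\eta_0$, let $\gamma=\eta_0/(4\cdot81^d)$, and take $\eta$ from Lemma \ref{l:step}. We work with the $j$th term of the sequence in Lemma \ref{l:start} and omit the index. All $o(1)$ terms refer to $j\to\infty$. By \eqref{e:F} and \eqref{e:bottom}, for large $j$ the couple $(I_0,0)$ is clean and $\eta$-light, and
\begin{equation}\label{e:top}
\sigma(R)\le(\theta_*+\gamma)9^d .
\end{equation}

We build a tree of dyadic cubes $I$, with heights $t_I$, such that every $(I,t_I)$ is clean. The root is $I_0$, with $t_{I_0}=0$. Write $R_I=R(I,t_I)$ and $W^\pm_I=W^\pm(I,t_I)$. A cube of the tree is \emph{terminal} if one of the following holds:
\begin{enumerate}[(T1)]
\item $\nu(R_I)>\eta\ell(I)^d$,
\item $\av f{W_I^+}>\eta$,
\item $\av g{W_I^-}>\eta$,
\item $\sigma(R_I)>(\theta_*+\eta_0)|9I|$.
\end{enumerate}
Otherwise it is \emph{active}, and we add its children to the tree, with the height $t'$ from Lemma \ref{l:step}(i). The root is active. If $I\subseteq J$ are in the tree, then
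\begin{equation}\label{e:nest}
R_I\subseteq R_J\qquad\text{and}\qquad|t_I-t_J|\le2\ell(J)-2\ell(I).
\end{equation}

By (C1), a point of $I_0$ that lies in no terminal cube belongs to the compact set $\pi(F\cap(\ol{I_0}\times[-2,2]))$. This set has measure at most $\nu(R)=o(1)$. The cubes of type (T1) have total measure $\lesssim\nu(R)/\eta=o(1)$, by the weak type inequality for the maximal function of the projection of $\nu|_R$. The next two lemmas treat the other types. Together these estimates give $1=|I_0|\le\frac12+o(1)$, and this contradiction will prove Proposition \ref{p:flat}.

\begin{lemma}
The terminal cubes of type (T4) have total measure at most $1/2$.
\end{lemma}

\begin{proof}
Let $\mu(J)=\sigma(R\cap\pi^{-1}(J))$. Let $\mathscr F$ be the family of dyadic cubes $J$ such that $J\subseteq9I$ and $\ell(J)=\ell(I)/2$ for some active $I$. By Lemma \ref{l:step}(ii), $\mu(J)\ge(\theta_*-\gamma)|J|$ for all $J\in\mathscr F$.

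The family $\mathscr F$ contains all dyadic cubes of side $1/2$ in $9I_0$. It also contains the parent and the siblings of each of its smaller members. Therefore the complement in $9I_0$ of finitely many disjoint cubes of $\mathscr F$ is a finite disjoint union of cubes of $\mathscr F$.

Call $J\in\mathscr F$ \emph{heavy} if $\mu(J)>(\theta_*+\eta_0)|J|$. For any disjoint heavy cubes $J_1,\dots,J_k$ we get
\[
(\theta_*+\gamma)9^d\ge\mu(9I_0)\ge(\theta_*-\gamma)9^d+\eta_0\sum_i|J_i| ,
\]
using \eqref{e:top}. So the maximal heavy cubes have total measure at most $2\gamma9^d/\eta_0$.

If $I$ is of type (T4), then $9I$ is a union of $9^d$ cubes of $\mathscr F$ of side $\ell(I)$, and one of them is heavy. Hence $I\subseteq9J$ for some maximal heavy $J$. The total measure of such $I$ is thus at most $2\gamma81^d/\eta_0=1/2$.
\end{proof}

\begin{lemma}
The terminal cubes of types (T2) and (T3) have total measure $o(1)$.
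\end{lemma}

\begin{proof}
In this proof, distances in $\R^d$ are measured in the norm $|\cdot|_\infty$. We first claim that for every $I$ in the tree,
\begin{equation}\label{e:cone}
|u-t_I|\le\ell(I)+2|p-z_I|\qquad\text{for all }(p,u)\in F\cap R .
\end{equation}
Let $J\supseteq I$ be the smallest cube of the tree with $(p,u)\in R_J$. If $J=I$, use (C1). Otherwise let $J'$ be the child of $J$ containing $I$. We have $|u-t_{J'}|\le2\ell(J)<9\ell(J')$ but $(p,u)\notin R_{J'}$. So $p\notin(9J')^\circ$, and $|p-z_I|\ge4\ell(J')=2\ell(J)$. Since $|u-t_I|\le3\ell(J)$ by (C1) and \eqref{e:nest}, the claim follows.

Let $\mathscr T$ be a finite family of terminal cubes of type (T2). Define $\psi(z)$ as the largest of
\[
-2,\qquad\sup_{(p,u)\in F\cap R}\big(u-20|z-p|\big),\qquad\max_{I\in\mathscr T}\big(t_I+5\ell(I)-20|z-z_I|\big).
\]
Then $\psi$ is as in Theorem \ref{t:dahl}, and the domain $D$ defined there lies in $R\setminus F$.

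Let $I\in\mathscr T$ and $|z-z_I|\le\ell(I)/20$. We check that $(z,\psi(z))\in W_I^+$. The term belonging to $I$ lies in $[t_I+4\ell(I),t_I+5\ell(I)]$, so it suffices to see that the others are smaller. We have $-2\le t_I$ by \eqref{e:nest}, and the supremum is at most $t_I+2\ell(I)$ by \eqref{e:cone}. If $J\in\mathscr T\setminus\{I\}$, then $I$ and $J$ are disjoint, so $\rho:=|z_I-z_J|\ge(\ell(I)+\ell(J))/2$. Applying \eqref{e:cone} to a point of $F$ in $J\times[t_J-\ell(J),t_J+\ell(J)]$ gives
\[
t_J+5\ell(J)\le t_I+\ell(I)+2\rho+7\ell(J)\le t_I+16\rho .
\]
Since $20|z-z_J|\ge20\rho-\ell(I)\ge18\rho$, the term belonging to $J$ is at most $t_I$.

By (C1), $f$ is superharmonic in $R_I\cap\{x_n>t_I+\ell(I)\}$. So (T2) and (S1) give $f\gtrsim\eta$ on $W_I^+$. Thus $f\gtrsim\eta$ on the graph of $\psi$ over $S=\bigcup_{I\in\mathscr T}\frac1{10}\ol I$. The minimum principle in $D$ and Theorem \ref{t:dahl} give $f\gtrsim\eta|S|^q$ on $I_0\times[6,7]$. Therefore
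\[
\Big(\sum_{I\in\mathscr T}|I|\Big)^q\lesssim\frac1\eta\int_{R^+}f=o(1),
\]
uniformly in $\mathscr T$. For type (T3), reflect in $\Pi$ and use $g$ in place of $f$.
\end{proof}

\section{The proof of Theorem \ref{t:main}}\label{s:main}

In this section we fix an open set $\Omega$, an arbitrary set $E$, a Radon measure $\sigma$, and constants $c,s,r_0$. A ball $\ol B(x,\rho)$ is \emph{admissible} if $x\in E$ and, for all $\rho\le t\le r_0$, the ball $B(x,t)$ has $\sigma$-measure at least $t^d$ and is $(c,s)$-obstructed or $c$-leaky. Enlarging the radius preserves admissibility.

\begin{lemma}\label{l:escape}
For every $M$ there is $\ve=\ve(M,c,d,s)\in(0,\frac12]$ such that the following holds. Let $K$ be a finite union of admissible balls $B_i=\ol B(x_i,r_i)$. Let $0<\delta=\dist(y,K)\le r_0/2$ and $O=B(y,10\delta)$. If
\[
\sigma(O)\le M\delta^d\qquad\text{and}\qquad\sum_{B_i\cap O\ne\emptyset}r_i^d\le\ve\delta^d,
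\]
then $\bP^y(\tau_\Omega\le T_K\wedge\tau_O)\ge\ve$.
\end{lemma}

\begin{proof}
Discard the balls that miss $O$, and put $T=T_K\wedge\tau_O$. Let $\Omega_k\uparrow\Omega$, where each $\Omega_k$ is the interior of a finite union of closed dyadic cubes, and so is Wiener regular. Put
\[
F=\partial K,\qquad\nu=\sum_i\cH^d|_{\partial B_i},\qquad\tilde\sigma=C_d(\sigma+\nu),
\]
with $C_d$ a large dimensional constant. Let $v_k(x)=\bP^x(\tau_{\Omega_k}\le T)$ on $O\setminus K$, and $v_k=1$ in the interior of $K$. Then $v_k$ is continuous on $O\setminus F$, harmonic in $(\Omega_k\cap O)\setminus K$, and equal to its maximum value $1$ elsewhere. So it is superharmonic.

We check that $(F,\Omega,\tilde\sigma,\nu,v_k)$ is a configuration on $O$, with $c$ replaced by a small $c'=c'(c,d)$. Let $B=B(x,t)$, where $x\in F\cap\partial B_i$ and $\ol{4B}\subseteq O$. If $t\le2r_i$, then $\nu(B)\gtrsim t^d$, which gives both requirements. If $t>2r_i$, then $B$ contains $B'=B(x_i,t/2)$, so $\tilde\sigma(B)\ge t^d$. If $B'$ is obstructed, so is $B$, by Lemma \ref{l:obs}(i).

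It remains to consider the case in which $B'$ is leaky and $\nu(4B)<c't^d$. The point $x$ is interior to no $B_l$. So if $B_l$ meets $2B'$, then $\partial B_l$ meets $2B$, and it contributes $\gtrsim\min(r_l,t)^d$ to $\nu(4B)$. For small $c'$, these balls therefore have $\sum r_l^d\le c(t/2)^d$. Since $v_k(w)\ge\bP^w(\tau_\Omega\le T_K\wedge\tau_{2B'})$ for $w\in B'\setminus F$, leakiness gives $\av{v_k}B\ge2^{-n}c$. This verifies \eqref{e:alt}.

We have $\nu(O)\lesssim\ve\delta^d$ and $\tilde\sigma(O)\lesssim(M+1)\delta^d$. For small $\ve$, Proposition \ref{p:key} gives $v_k(y)\ge\ve$. Now let $k\to\infty$ and use $\tau_{\Omega_k}\uparrow\tau_\Omega$.
\end{proof}

\begin{proposition}\label{p:hit}
Suppose also that $\sigma(B(x,t))\le At^d$ for $x\in E$ and $t\le r_0$. There is $\alpha=\alpha(A,c,d,s)\in(0,1)$ with the following property. Let $B$ be a ball of radius $r\le r_0/12$. Let $K$ be a finite union of admissible balls $\ol B(x_i,r_i)$ with centers in $B$ and $m(K)\le r^d$. Then
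\[
h_K(x)\le2\big(m(K)/r^d\big)^\alpha h_{\ol{2B}}(x)\qquad\text{for all }x\in\Omega\setminus2B .
\]
\end{proposition}

\begin{proof}
Take $\ve$ from Lemma \ref{l:escape} with $M=12^dA$, and put $\kappa=78^{-d}\ve$. Let $\mu$ be the sum of the point masses of weight $r_i^d$ at $x_i$. For $k\ge0$, let $\rho_{i,k}$ be the largest $t$ with $\mu(\ol B(x_i,t))\ge\kappa^kt^d$. Then
\[
\rho_{i,0}\ge r_i,\qquad\rho_{i,k+1}\ge\kappa^{-1/d}\rho_{i,k}\ge6\rho_{i,k},\qquad\rho_{i,k}^d\le\kappa^{-k}m(K).
\]
Put $K_k=\bigcup_i\ol B(x_i,\rho_{i,k})$, and let $N$ be the largest integer with $\kappa^{-N}m(K)\le r^d$. Then $K\subseteq K_0\subseteq\dots\subseteq K_N\subseteq2B$. We claim that
\begin{equation}\label{e:iter}
h_{K_k}(y)\le1-\ve\qquad\text{for }0\le k<N\text{ and }y\in\partial K_{k+1}.
\end{equation}

Choose a disjoint subfamily of the balls $\ol B(x_i,\rho_{i,k})$ whose triples cover $K_k$. Let $K'$ be the union of these triples, which are admissible. For every $i$ we have $|y-x_i|\ge\rho_{i,k+1}\ge6\rho_{i,k}$. So the distance from $y$ to the $i$th triple is at least $|y-x_i|/2$.

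Let $\delta=\dist(y,K')$, so that $0<\delta\le r$, and let $x_l$ be the center of a nearest triple. Then $|y-x_l|\le2\delta$. Hence $O=B(y,10\delta)\subseteq B(x_l,12\delta)$ and $\sigma(O)\le M\delta^d$. If the $i$th triple meets $O$, then $|y-x_i|<20\delta$, and so $\ol B(x_i,\rho_{i,k})\subseteq\ol B(x_l,26\delta)$. Also $26\delta>|y-x_l|\ge\rho_{l,k+1}$. Summing over the triples that meet $O$, we get
\[
\sum(3\rho_{i,k})^d\le3^d\kappa^{-k}\mu\big(\ol B(x_l,26\delta)\big)\le3^d\kappa(26\delta)^d=\ve\delta^d .
\]
Lemma \ref{l:escape} gives $h_{K_k}(y)\le h_{K'}(y)\le1-\ve$, which is \eqref{e:iter}.

By the strong Markov property, $h_{K_k}(x)\le(1-\ve)h_{K_{k+1}}(x)$ for $k<N$. Thus $h_K(x)\le(1-\ve)^Nh_{\ol{2B}}(x)$. Since $\kappa^{N+1}<m(K)/r^d$, the result follows with $\alpha=\log(1-\ve)/\log\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Every closed ball centered on $E$ is admissible. By inner regularity we may assume $F$ is compact. Then $F$ lies in the interior of a ball set $K$ with centers in $F$ and $m(K)\le2^d\cH^d_\infty(F)+\eta$, where $\eta>0$ is arbitrary. If $m(K)\le r^d$, Proposition \ref{p:hit} and Lemma \ref{l:kill} give
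\[
\omega^x(F)\le h_K(x)\lesssim\big(m(K)/r^d\big)^\alpha\omega^x(4B).
\]
If $m(K)>r^d$, the resulting bound on $\omega^x(F)$ is trivial. Let $\eta\to0$.
\end{proof}

\begin{remark}\label{r:E'}
Theorem \ref{t:main} gives back the set $E'$ of Theorem \ref{t:azzam}. Let $E$ be Borel, put $\bar\omega=r^d\omega^x/\omega^x(4B)$, and let $\Lambda\ge1$. Remove from $E\cap B$ the points $\xi$ with $\bar\omega(B(\xi,t))>\Lambda t^d$ for some $t\le r$. By Vitali's lemma they have content $\lesssim r^d/\Lambda$, so by \eqref{e:main} they have $\bar\omega$-measure $\lesssim\Lambda^{-\alpha}r^d$. Remove also the points where $d\bar\omega/d\cH^d<1/\Lambda$. These have $\bar\omega$-measure at most $\cH^d(E\cap B)/\Lambda\lesssim r^d/\Lambda$.

On the remaining set $E'$ we have $\cH^d\le\Lambda\bar\omega$, and $\bar\omega(B(\xi,t))\le\Lambda t^d$ for $\xi\in E'$ and $t\le r$. When $\omega$ is doubling, as in an NTA domain, these bounds and \eqref{e:main} are the two halves of $A_\infty$-equivalence.
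\end{remark}

\section{Proofs of Theorems \ref{t:iff}, \ref{t:dens} and \ref{t:hw}}\label{s:rest}

We will use the following packing estimate twice. Let $B$ have radius $r$, let $0<\gamma<1$, and suppose $\sigma(B(\xi,\gamma r))\ge(\gamma r)^d$ for $\xi\in E$. A $2\gamma r$-separated subset of $E\cap2B$ has at most $(\gamma r)^{-d}\sigma(3B)$ points. Hence
\begin{equation}\label{e:nbhd}
|\{y\in\ol B:\dist(y,E)<\gamma r\}|\lesssim\gamma r\,\sigma(3B).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:iff}]
That (a) implies (b) is Proposition \ref{p:hit} together with Lemma \ref{l:kill}. That (b) implies \eqref{e:main} was shown in the proof of Theorem \ref{t:main}.

Assume (b). Let $B$ be centered on $E$ and have radius $r\le cr_0$, and let $K$ be a ball set with centers in $E$ and $m(K)\le cr^d$. Here $c$ is small and will be chosen last. We may discard the balls that miss $2B$, so that all centers lie in $3B$. By \eqref{e:nbhd}, there is $\gamma=\gamma(A,d)$ such that $Y=\{x\in B:\dist(x,E)\ge\gamma r\}$ has measure at least $|B|/2$.

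Cover $E\cap3B$ by $\lesssim\gamma^{-n}$ balls of radius $\gamma r/2$ centered on $E$, and split $K$ according to which of them contains each center. Applying (b) to each part gives $h_K\lesssim c^\alpha$ on $Y$. By Lemma \ref{l:bour}, $\bP^x(\tau_\Omega<\tau_{2B})\ge c_1$ on $B$, with $c_1>0$ independent of $c$. So for small $c$ and $x\in Y$,
\[
\bP^x(\tau_\Omega\le T_K\wedge\tau_{2B})\ge c_1-h_K(x)\ge c_1/2\ge2c .
\]
Thus $B$ is $c$-leaky.
\end{proof}

The next lemma is the main step toward Theorem \ref{t:dens}. For NTA domains and $\sigma=\cH^d|_{\partial\Omega}$ it is due to Badger \cite{Bad}.

\begin{lemma}\label{l:point}
Let $\Omega$ be a domain, $\omega=\omega^{x_0}$, and let $F\subseteq\partial\Omega$ be compact with $\cH^d(F)=0$. Suppose that for $\xi\in F$ and $r\le r_0$, the ball $B(\xi,r)$ is $(c,s)$-obstructed and $\sigma(B(\xi,r))\ge r^d$. Then for $\omega$-a.e.\ $\xi\in F$,
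\begin{equation}\label{e:blow}
\lim_{r\to0}\left(\frac{\sigma(B(\xi,r))}{r^d}+\frac{\omega(B(\xi,r))}{\omega(B(\xi,r/100))}\right)=\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi\in F\cap\supp\omega$, and let $B=B(\xi,r)$ be a small ball for which the sum in \eqref{e:blow} is at most $M$. We show that $\omega(B\setminus F)\gtrsim_M\omega(B)$. The lemma then follows from the Besicovitch density theorem.

Let $Y=\{y\in\frac1{20}\ol B:\dist(y,F)\ge\gamma r\}$ and $N=\frac1{20}\ol B\setminus Y$, with $\gamma$ small. By \eqref{e:nbhd}, $|N|\lesssim M\gamma r^n$. A Brownian path from $x_0$ that exits $\Omega$ in $\frac1{100}B$ first enters $\frac1{50}\ol B$ at some point $w$. It then crosses each sphere $\partial B(w,t)$, $r/200<t<r/100$, before leaving $\Omega$. If it does not visit $Y$ before $\tau_\Omega$, all the first crossing points lie in $N$.

Each first crossing point is uniformly distributed on its sphere. Averaging in $t$, we see that the last event has conditional probability $\lesssim|N|/r^n$. By Lemma \ref{l:kill},
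\[
\omega(B)/M\le\omega(\tfrac1{100}B)\le h_Y(x_0)+CM\gamma\,h_{\frac1{50}\ol B}(x_0)\le h_Y(x_0)+C'M\gamma\,\omega(B).
\]
Fix $\gamma$, depending on $M$, so that $h_Y(x_0)\ge\omega(B)/(2M)$.

Cover $F$ by the interior of a ball set $K$ with centers in $F$ and $m(K)$ as small as we like. For $y\in Y\cap\Omega$ we then have $\gamma r/2\le\delta:=\dist(y,K)\le r/20$. So $\ol B(y,10\delta)\subseteq B$ and $\sigma(B(y,10\delta))\le M(2/\gamma)^d\delta^d$. Lemma \ref{l:escape} gives $\omega^y(B\setminus F)\gtrsim_M1$. By the strong Markov property, $\omega(B\setminus F)\gtrsim_Mh_Y(x_0)\gtrsim_M\omega(B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dens}]
If (c) holds, differentiation of measures on each graph shows that $\omega$ has a positive and finite density $\omega$-a.e.\ on $E$. This gives (a) and (b).

Assume (a), or assume (b) and put $\sigma=\omega$. Then \eqref{e:blow} fails at $\omega$-a.e.\ point of $E$. Under (b), this is seen along radii realizing the lower density. Under (a), the first term in \eqref{e:blow} is bounded. The second tends to infinity only where $\omega(B(\xi,r))=o(r^n)$, and such points form an $\omega$-null set.

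Let $E_k$ be the closure of the set of $\xi\in E$ such that, for all $r\le1/k$, the ball $B(\xi,r)$ is $(\frac1k,d+\frac1k)$-obstructed and has $\sigma$-measure at least $r^d/k$. These sets cover $\omega$-almost all of $E$. By Lemma \ref{l:obs}(i), the same two properties hold on all of $E_k$ with smaller constants. So $E_k$ has locally finite $\cH^d$-measure. Lemma \ref{l:point}, applied with a multiple of $\sigma$, shows that compact $\cH^d$-null subsets of $E\cap E_k$ are $\omega$-null. Hence $\omega|_E\ll\cH^d$.

Finally we use \cite[Theorem 1.1]{AHMMMTV}: for any domain, if $\omega\ll\cH^d$ on a subset of the boundary of finite $\cH^d$-measure, then $\omega$ restricted to that subset is carried by countably many Lipschitz graphs. Applying this to bounded parts of $E\cap E_k$ gives (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hw}]
For $z\in Z\cap B$, let $\mathscr M(z)=\sup_{0<t\le5r}t^{-d}\omega^x(B(z,t))$. Let $S$ be a compact subset of $\{\mathscr M>\lambda\}$. There are finitely many disjoint balls $B(z_i,t_i)$, centered on $S$, whose triples cover $S$ and which satisfy $\omega^x(B(z_i,t_i))>\lambda t_i^d$.

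Each of these balls meets $\partial\Omega$. By Lemma \ref{l:obs}(i), the balls $\ol B(z_i,2t_i)$ are admissible for $E=Z$, $\sigma=A\cH^d|_Z$, and the constant $2^{-n}c$. Proposition \ref{p:hit} and Lemma \ref{l:kill}, applied to $10B$, give
\[
\lambda\sum t_i^d\le\omega^x\Big(\bigcup B(z_i,t_i)\Big)\lesssim\Big(\sum t_i^d/r^d\Big)^\alpha\omega^x(40B).
\]
(The last inequality is trivial if $\sum t_i^d>r^d$.) Since $\cH^d(S)\lesssim\sum t_i^d$, we conclude that
\[
\cH^d(\{\mathscr M>\lambda\})\lesssim r^d\min\Big\{1,\Big(\frac{\omega^x(40B)}{\lambda r^d}\Big)^{1/(1-\alpha)}\Big\}.
\]
Integrating in $\lambda$ gives the desired estimate with $\mathscr M$ in place of $G/\delta_\Omega$, for any $1<p<1/(1-\alpha)$.

It remains to show that $G(x,y)\lesssim\delta\mathscr M(y)$ for $y\in Z\cap B\cap\Omega$, where $\delta=\delta_\Omega(y)$. Let $B'=B(\zeta,\delta)$, with $\zeta\in\partial\Omega$ nearest to $y$. By the mean value property, $\delta^nG(x,y)$ is a constant times the expected time spent in $B(y,\delta/2)\subseteq2B'$ before $\tau_\Omega$. Starting in $\ol{2B'}$, the path leaves $4B'$ in expected time $\lesssim\delta^2$. By Lemma \ref{l:kill}, it leaves $\Omega$ first with probability $\gtrsim1$. Summing over successive returns to $\ol{2B'}$, we get
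\[
\delta^nG(x,y)\lesssim\delta^2h_{\ol{2B'}}(x)\lesssim\delta^2\omega^x(B(y,5\delta))\lesssim\delta^{n+1}\mathscr M(y).\qedhere
\]
\end{proof}

\section{Appendix}

\begin{lemma}
Let $E\subseteq\R^n$ be bounded, and let $g:E\to Z$ be an $L$-bi-Lipschitz map into a metric space. Suppose $r^d/A\le\cH^d(B_Z(z,r))\le Ar^d$ for $z\in g(E)$ and $r<r_0$. Then $E$ is $(C,r_0/C)$-subregular for some $C=C(A,d,L)$.
\end{lemma}

\begin{proof}
Extend $g^{-1}$ to an $L'$-Lipschitz map $\Phi:Z\to\R^n$, with $L'=\sqrt nL$, and let $\rho(z)=\dist(z,g(E))$. Let $\mu_z$ be normalized Lebesgue measure on $B(\Phi(z),\rho(z))$, or the unit mass at $\Phi(z)$ if $\rho(z)=0$. For $r_1=r_0/C$ with $C$ large, set
\[
\sigma=\int_{\{\rho<r_1\}}\mu_z\,d\cH^d(z).
\]
This measure is finite, because $g(E)$ is totally bounded.

Let $\xi\in E$ and $t\le r_1$. If $|z-g(\xi)|<t/(L'+1)$, then $\mu_z(B(\xi,t))=1$. So $\sigma(B(\xi,t))\gtrsim_Lt^d$.

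Conversely, suppose $\mu_z(B(\xi,t))>0$, and choose $\xi'\in E$ with $|z-g(\xi')|<\rho(z)+t$. Then $|\xi'-\xi|\le(L'+1)(\rho(z)+t)$, and hence $|z-g(\xi)|\lesssim_L\rho(z)+t$. Also $\mu_z(B(\xi,t))\le\min\{1,(t/\rho(z))^n\}$. Splitting according to the dyadic size of $\rho(z)/t$ gives
\[
\sigma(B(\xi,t))\lesssim_L\sum_{k\ge0}2^{-kn}(2^kt)^d\lesssim t^d .
\]
A constant multiple of $\sigma$ therefore satisfies \eqref{e:sub}.
\end{proof}

\end{document}
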